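\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\br}{\bar r}
\newcommand{\bc}{\bar c}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title{On the set of covers of a sofic shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The paper exhibits a mixing sofic shift for which it is undecidable whether a given mixing subshift of finite type factors onto it. In fact, every recursively enumerable set is encoded in the covers of some mixing sofic shift, by subshifts of finite type that all have the zeta function of its minimal right-resolving cover. The problem remains undecidable when one is allowed to pass to powers.
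\end{abstract}
\maketitle

\section{Introduction}

Following \cite{T}, we call a factor map from a subshift of finite type (an SFT) onto a sofic shift $Y$ a cover of $Y$. The minimal right-resolving cover, \cite{F}, Krieger's future cover, \cite{Kr1}, and the canonical covers which Thomsen derives from them in \cite{T} are distinguished members of a collection that is otherwise hard to survey. This paper is about the whole collection, and about the first question one can ask of it: which SFTs occur?

For covers of larger entropy than $Y$ there are the factor theorems of Boyle, \cite{Bo1}, and Krieger, \cite{Kr2}. The canonical covers have the same entropy as $Y$, and here less is known. When $Y$ is of almost finite type, every irreducible cover factors through the minimal right-resolving one, \cite{BKM}, so the question is about factor maps between SFTs. For mixing SFTs, Boyle, Marcus and Trow described in terms of dimension groups when all large powers of one factor onto the same powers of another, \cite{BMT}, and Ashley settled the existence of right-closing factor maps, \cite{A}. See \cite{Bo3} for a survey of these problems. For a general irreducible sofic shift Nasu introduced the core matrix, which constrains the spectrum of every cover, \cite{N}. Williams showed that the core need not be the spectrum of any cover, \cite{W}, and Trow and Williams found constraints at the level of dimension groups, \cite{TW}. These are necessary conditions, and one could hope to complete them to a criterion. A recent preprint shows that conjugacy of mixing SFTs is decidable, \cite{C}.

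The main result of the paper, Theorem \ref{main}, is that there is no effective criterion. For every recursively enumerable set $S$ of positive integers we construct a mixing sofic shift $Y$ and a computable sequence $X_1,X_2,\dots$ of mixing SFTs such that $X_n$ factors onto $Y$ exactly when $n\in S$. All $X_n$ have the zeta function of the minimal right-resolving cover of $Y$, so neither entropy nor periodic points play a role. Passing to powers does not help. Moreover, $Y$ fails to be of finite type only because of one fixed point: every word other than $0,00,000,\dots$ is synchronizing.

The reason is a non-linear constraint on covers. There are linear relations between the follower sets of $Y$, and also between its predecessor sets. A cover can respect some relations of each kind, and each relation it fails to respect costs an eigenvalue. We show that the two groups of respected relations must be orthogonal for certain bilinear forms. Conversely, we show that enough orthogonal pairs are realized by covers to encode Diophantine equations.

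Several ingredients have known origins. Describing a state by a rectangle of pasts and futures is standard for unambiguous automata, \cite{BPR}. The encoding of arithmetic by joins and meets goes back to von Staudt. Changing a spectrum by high-order terms in a polynomial matrix is in the spirit of Kim, Ormes and Roush, \cite{KOR}, and the argument modulo a prime in Lemma \ref{degree} is akin to the degree constraints in \cite{Bo2} and \cite{Tr}. Apart from material in \cite{LM}, the results we use without proof are Ashley's theorem and the negative solution of Hilbert's tenth problem.

\section{The theorem and the basic constructions}

\subsection{Setup and notation}

We use the terminology of \cite{LM}. In particular, $X_A$ is the edge shift of a matrix $A$, and $X^k$ is the $k$th higher power shift of $X$. A \emph{lattice} is a finitely generated free abelian group, and a subgroup is \emph{pure} when the quotient is torsion free. Standard basis vectors are denoted by $e_i$. Matrices act on row vectors from the right and on column vectors from the left.

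For an endomorphism $A$ of a lattice let $\D(A)$ be the cokernel of $I-tA$ over $\Z[t,t^{-1}]$. Then $\D(A)\simeq\D(A')$ if and only if $A$ and $A'$ are shift equivalent over $\Z$. In that case the same holds for $A^k$ and $A'^k$, and $\det(I-tA)=\det(I-tA')$, and
$$
\coker (I-A)^i\simeq\coker (I-A')^i,\qquad i\geq 1,
$$
since $\coker(I-A)^i\simeq\D(A)/(1-t)^i\D(A)$. Conjugate edge shifts have shift equivalent matrices. See Chapter 7 of \cite{LM}.

Suppose that a set $Q$ of vertices meets every cycle in the graph of $A$. Let $A(t)$ be the matrix indexed by $Q$ which counts the paths with no interior vertex in $Q$, a path of length $j$ having weight $t^j$. Eliminating the other generators shows that $\D(A)\simeq\coker(I-A(t))$.

\begin{thm}[Ashley, \cite{A}]\label{ashley}
Let $A$ and $A'$ be primitive matrices with the same spectral radius. Assume that the dimension group of $A'$ is a quotient of that of $A$, and that the period of every periodic point of $X_A$ is divisible by the period of some periodic point of $X_{A'}$. Then there is a right-closing factor map from $X_A$ onto $X_{A'}$.
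\end{thm}

We only need the case $\D(A)\simeq\D(A')$. Then the dimension triples are isomorphic and the zeta functions agree, so the assumptions hold.

\begin{thm}[Davis, Putnam, Robinson and Matiyasevich, see \cite{M}]\label{dprm}
Let $S$ be a recursively enumerable set of positive integers. There is an integer polynomial in variables $x_0,\dots,x_m$ such that $S$ is the set of values of $x_0$ at its integer zeros.
\end{thm}

Our aim is the following.

\begin{thm}\label{main}
Let $S$ be a recursively enumerable set of positive integers. There are a mixing sofic shift $Y$ and a computable sequence of mixing edge shifts $X_1,X_2,\dots$, all with the zeta function of the minimal right-resolving cover of $Y$, such that the following are equivalent for every $n\geq1$.
\begin{itemize}
\item[a)] $n\in S$.
\item[b)] $X_n$ factors onto $Y$.
\item[c)] $X_n^k$ factors onto $Y^k$ for some $k\geq1$.
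\end{itemize}
\end{thm}

The proof is completed in Section \ref{final}.

\subsection{Sofic shifts with an idle letter}\label{idle}

Let $R$ and $\Lambda$ be finite sets, whose elements we call \emph{tags}. Let $P$ be an $R\times\Lambda$ matrix of zeros and ones with no zero row or column, and let $T$ be a $\Lambda\times R$ matrix of non-negative integers. Take an alphabet consisting of a letter $0$ and, for each $(\lambda,\rho)$, of $T(\lambda,\rho)$ letters $a$ with \emph{left tag} $\lambda(a)=\lambda$ and \emph{right tag} $\rho(a)=\rho$. Let $Y(P,T)$ be the subshift defined by the rule
\begin{equation}\label{rule}
a0^jb\ \text{ may occur, for }a,b\neq0\text{ and }j\geq0,\text{ only if }\ P(\rho(a),\lambda(b))=1.
\end{equation}
It has a right-resolving presentation with vertex set $R$. There is a loop labeled $0$ at each vertex, and an edge from $\rho$ to $\rho(a)$ labeled $a$ whenever $P(\rho,\lambda(a))=1$. The adjacency matrix is $I+PT$.

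A word containing a non-zero letter is synchronizing. We give it the left tag of its first non-zero letter and the right tag of its last. With these tags $Y(P,T)^k=Y(P,T_k)$, where $T_k=\sum_{j\geq1}\binom kj T(PT)^{j-1}$. Thus
$$
I+PT_k=(I+PT)^k,\qquad I+T_kP=(I+TP)^k.
$$
Elements of $\Z^R$ are rows and elements of $\Z^\Lambda$ are columns. Set
$$
K:=\{x\in\Z^R: xP=0\},\qquad C:=\{y\in\Z^\Lambda: Py=0\}.
$$

\subsection{Rectangle systems}

\begin{definition}
A \emph{rectangle system} for $P$ consists of a finite set $Q$ of states, a non-empty family of subsets of $Q$ for each $\rho\in R$ (the \emph{row sets} with tag $\rho$), and a non-empty family of subsets of $Q$ for each $\lambda\in\Lambda$ (the \emph{column sets} with tag $\lambda$). It is required that
$$
\#(r\cap c)=P(\rho,\lambda)
$$
for every row set $r$ with tag $\rho$ and every column set $c$ with tag $\lambda$.
\end{definition}

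We identify row sets with row vectors and column sets with column vectors, so that $rc=P(\rho,\lambda)$. Let $\Delta$ be the smallest pure subgroup containing all differences of two row sets with the same tag. Define $\Delta'$ in the same way from the column sets. Every row set annihilates $\Delta'$, and we obtain a lattice
$$
M:=\Delta'^{\perp}/\Delta .
$$
The row sets with tag $\rho$ all define the same element $\br(e_\rho)$ of $M$. The column sets with tag $\lambda$ all define the same functional $\bc(e_\lambda)$ on $M$. Extending linearly, we have $\br(x)\bc(y)=xPy$. In particular,
$$
N:=\ker\br\subseteq K,\qquad N':=\ker\bc\subseteq C.
$$
We say that the system is \emph{full} when $\Delta$ and $\Delta'$ are generated by the differences just mentioned, and every state lies in some row set and in some column set.

\subsection{The cyclic block}

Let $P_\circ$ be the matrix indexed by $\Z/8\Z$ with $P_\circ(\rho,\lambda)=1$ exactly when $\lambda-\rho\in\{0,1,2,3\}$. Over $\Z$, and over every field, its left kernel $K_\circ$ and its right kernel $C_\circ$ consist of the vectors $x$ of period $4$ with $x_0+x_1+x_2+x_3=0$. For $0\leq i\leq3$ let $\epsilon_i$ be the indicator vector of $\{i,i+4\}$. For $x\in K_\circ$ and $y\in C_\circ$ set
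$$
\langle x,y\rangle:=\sum_{0\leq j<i\leq3}x_iy_j .
$$
Then $\langle\epsilon_j-\epsilon_i,y\rangle=y_i+\dots+y_{j-1}$ for $i<j$, so this is a perfect pairing. We use the basis
$$
\alpha:=\epsilon_0-\epsilon_3,\qquad\beta:=\epsilon_0-\epsilon_1,\qquad\gamma:=\epsilon_0-\epsilon_2
$$
of $K_\circ$.

From now on $R=\Lambda$, and $P$ is block diagonal with $J$ copies of $P_\circ$ and a number of $1\times1$ entries $(1)$. The word \emph{block} will refer only to the copies of $P_\circ$. Then $K=\bigoplus_jK_j$ and $C=\bigoplus_jC_j$, with $K_j=K_\circ$ and $C_j=C_\circ$. We write $x^j$ and $y^j$ for the components.

\begin{lemma}\label{orth}
For every rectangle system for $P$ we have $\langle x^j,y^j\rangle=0$ for all $x\in N$, $y\in N'$ and all $j$. Hence $\rk N+\rk N'\leq3J$, and when equality holds, $N=\bigoplus_j(N\cap K_j)$.
\end{lemma}

\begin{proof}
Fix $j$. When $\rho,\lambda$ lie in the $j$th block and $P(\rho,\lambda)=1$, let $\phi(\rho,\lambda)\in\{0,1,2,3\}$ represent $\lambda-\rho$. Put $\phi=0$ on all other pairs. A non-empty rectangle $R_1\times\Lambda_1$ on which $P=1$ lies in one diagonal summand of $P$. For $\rho,\rho'\in R_1$ and $\lambda,\lambda'\in\Lambda_1$ the integer
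$$
\phi(\rho,\lambda)-\phi(\rho',\lambda)+\phi(\rho',\lambda')-\phi(\rho,\lambda')
$$
is divisible by $8$ and has absolute value at most $6$, so it vanishes. On such a rectangle $\phi$ is therefore the sum of a function of $\rho$ and a function of $\lambda$.

Since $x\in N$, there are rational combinations $\xi_\rho$ of row sets with tag $\rho$, with coefficient sum $x_\rho$, such that $\sum_\rho\xi_\rho=0$. Likewise there are combinations $\eta_\lambda$ of column sets, with coefficient sum $y_\lambda$, such that $\sum_\lambda\eta_\lambda=0$. For a state $q$ we have $P=1$ on the rectangle $\{\rho:\xi_\rho(q)\neq0\}\times\{\lambda:\eta_\lambda(q)\neq0\}$. It follows that
$$
\sum_{\rho,\lambda}\phi(\rho,\lambda)\xi_\rho(q)\eta_\lambda(q)=0 .
$$
Sum over $q$ and use $\xi_\rho\eta_\lambda=x_\rho y_\lambda P(\rho,\lambda)$. This gives
$$
0=\sum_{\rho,\lambda}\phi(\rho,\lambda)x_\rho y_\lambda
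=2\sum_{i,l=0}^3x^j_iy^j_l\,(l-i)+8\sum_{l<i}x^j_iy^j_l=8\langle x^j,y^j\rangle .
$$

The direct sum of the projections of $N$ to the $K_j$ is thus orthogonal to $N'$ for the perfect pairing $\sum_j\langle x^j,y^j\rangle$. Its rank is at most $3J-\rk N'$, and it contains the pure subgroup $N$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{slopes}
For every $\sigma\in\Z$ one can construct a full rectangle system for $P_\circ$ such that $\rk M=8$, the image of $\br$ is pure, and $\ker\br=\Z(\alpha+\sigma\beta)$.
\end{lemma}

\begin{proof}
The definitions of $\Delta,\Delta',M,\br$ and $\bc$ make sense over a field, using linear spans of the differences. Let $L\subseteq K_\circ$ be pure. Say that a system has \emph{type} $L$ when every state lies in a row set and in a column set, and over every field we have $\dim M=8$, $\ker\br=L$ and $\ker\bc=L^\perp$.

For such a system $\dim\Delta+\dim\Delta'$ is independent of the field. Neither dimension can increase on reduction modulo a prime, so both are independent of the field. Hence the system is full. The rank of $\br$ is also independent of the field, so its image is pure. It suffices therefore to obtain the type $\Z(\alpha+\sigma\beta)$.

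\emph{The types $\Z(\epsilon_j-\epsilon_i)$, $i<j$.} Identify the tag $\rho$ with the arc $\{\rho,\dots,\rho+3\}$. The points $i,j,i+4,j+4$ cut $\Z/8\Z$ into four half-open arcs, which we call pieces. Each of the arcs $\rho=i,j,i+4,j+4$ is a union of two pieces. Take as states the four pieces and the four remaining arcs $\rho$. The row set with tag $\rho$ consists of the two pieces, or of $\rho$ itself. The column set with tag $\lambda$ consists of the states containing $\lambda$.

Then $\Delta=\Delta'=0$ and $\dim M=8$. The only relation between the row sets is $\epsilon_j-\epsilon_i$. The kernel of $\bc$ consists of the $y\in C_\circ$ with sum zero on each piece, that is, with $y_i+\dots+y_{j-1}=0$. This is the orthogonal complement of $\epsilon_j-\epsilon_i$.

\emph{Joins.} Consider systems of types $L_1$ and $L_2$, with $L_1\cap L_2=0$ over every field. On the disjoint union of the state sets, take as row sets the row sets of either system. Take as column sets all unions $c_1\cup c_2$ of column sets with the same tag, one from each system. Over any field,
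$$
M=(M_1\oplus M_2)/\{(\br_1(x),-\br_2(x))\}.
$$
The map $x\mapsto(\br_1(x),-\br_2(x))$ is injective, so $\dim M=16-8$. Furthermore, $\ker\br=L_1+L_2$ and $\ker\bc=L_1^\perp\cap L_2^\perp$. So the new system has type $L_1+L_2$.

\emph{Meets.} If instead $L_1+L_2=K_\circ$ over every field, the same construction with rows and columns interchanged gives the type $L_1\cap L_2$.

Set $\gamma':=\epsilon_1-\epsilon_2$ and $\gamma'':=\epsilon_2-\epsilon_3$. By joins we obtain the types
$$
H_1:=\Z\alpha+\Z\beta=\{x_2=0\},\qquad H_2:=\Z\gamma''+\Z\beta=\{x_0+x_1=0\}.
$$
Over no field does $\gamma$ or $\gamma'$ lie in $H_1$ or $H_2$. A line in one of these planes can therefore be joined with $\gamma$ or $\gamma'$, and the result met with the other plane. We have $\alpha-\gamma=\gamma''$ and $\gamma''+\gamma'=\alpha-\beta$. So using first $\gamma$ and then $\gamma'$ takes the line of $\alpha+\sigma\beta$ to that of $\gamma''+\sigma\beta$, and on to that of $\alpha+(\sigma-1)\beta$. Using first $\gamma'$ and then $\gamma$ takes it to that of $\alpha+(\sigma+1)\beta$. Starting from $\Z\alpha$ we reach every $\sigma$.
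\end{proof}

\section{The sofic shift of a system of equations}

\subsection{Equations as rank conditions}

Fix a finite system of equations of the form
\begin{equation}\label{eqs}
\ell_1(x)\ell_2(x)=\ell_3(x)
\end{equation}
in integer variables $x=(x_0,\dots,x_m)$, where $\ell_1,\ell_2,\ell_3$ are affine forms with integer coefficients. Any polynomial equation can be brought to this shape by introducing variables for products.

Let $V=\Z^{2m+4}$, with coordinate functions $s,s',v_0,\dots,v_m,v'_0,\dots,v'_m$. For $\ell=c+\sum c_ix_i$ put $\hat\ell:=cs+\sum c_iv_i$ and $\hat\ell':=cs'+\sum c_iv'_i$. List the following pairs of linear forms on $V$, in this order.
\begin{itemize}
\item[1)] $(s',v'_i)$ for $0\leq i\leq m$.
\item[2)] $(s,v_0)$.
\item[3)] $(s+s',v_0+v'_0)$.
\item[4)] $(s,v_i)$ and $(s+s',v_i+v'_i)$ for $1\leq i\leq m$.
\item[5)] $(s+\hat\ell'_1,\ \hat\ell_2+\hat\ell'_3)$ for each equation \eqref{eqs}.
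\end{itemize}
If the list has $n_0$ entries, repeat the $i$th entry $2^{n_0-i}$ times. This gives a list $(f_j,g_j)$, $1\leq j\leq J$, with $J=2^{n_0}-1$.

When $x$ is a solution, set $\Pi_x:=\{v_i=x_is,\ v'_i=x_is'\text{ for all }i\}\subseteq V$. There are then integers $\sigma_j$ such that
\begin{equation}\label{sigma}
g_j=\sigma_jf_j\quad\text{on }\Pi_x .
\end{equation}
Namely, $\sigma_j=x_i$ for the pairs in 1)--4), and $\sigma_j=\ell_2(x)$ for the pairs in 5). The next lemma is a converse.

\begin{lemma}\label{plane}
Let $\Pi\subseteq V$ be a pure subgroup of rank $2$. Assume that $s'(\Pi)=\Z$, that $(s',v_0)(\Pi)$ has finite index $n$ in $\Z^2$, and that
$$
\sum_{j=1}^J\rk\,(f_j,g_j)|_\Pi\leq J .
$$
Then the system has a solution with $|x_0|=n$.
\end{lemma}

\begin{proof}
All forms are restricted to $\Pi$, where $s'$ and $v_0$ are linearly independent. We claim that an entry of the list has positive rank when all earlier entries have rank one.

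This is clear for 1) and 2). If these have rank one, then $v'_i$ is a multiple of $s'$ and $s$ is a multiple of $v_0$. So $s+s'\neq0$, which is the claim for 3). If 3) also has rank one, then $s\neq0$, because $(s',v_0+v_0')$ has rank two. Thus $s$ and $s'$ are independent, and the first form in every remaining pair is non-zero. This proves the claim.

So if some entry does not have rank one, the first such entry has rank two. It is repeated more often than all later entries together, and the sum of the ranks exceeds $J$. Hence all pairs have rank one.

By 1) we have $v'_i=x_is'$, and $x_i\in\Z$ since $s'(\Pi)=\Z$. By 2)--4) we have $v_i=x_is$. By 5) the forms $s+\ell_1(x)s'$ and $\ell_2(x)s+\ell_3(x)s'$ are dependent, so $x$ is a solution.

Let $z$ generate $\Pi\cap\ker s'$. Then $|v_0(z)|=n$. All coordinates of $z$ are integer multiples of $s(z)$, and $\Pi$ is pure, so $s(z)=\pm1$. Thus $|x_0|=n$.
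\end{proof}

\subsection{The letters}

Let $P$ have $J$ blocks, and define an injective homomorphism $\iota:V\to K$ by
$$
\iota(z)^j:=f_j(z)\alpha+g_j(z)\beta .
$$
We introduce a finite set of \emph{chains} $\theta$. Each has a length $l(\theta)$ and an \emph{output} $o_\theta\in K$, as follows.
\begin{itemize}
\item There are $2m+2$ chains of length $4$, with the outputs $\iota(e_s)$, $\iota(e_{v_i})$ for $1\leq i\leq m$, and $\iota(e_{v'_i})$ for $0\leq i\leq m$.
\item There is one chain of length $3$, with output $\iota(e_{v_0})$.
\item There is one chain of length $2$, with output $\iota(e_{s'})$.
\item There are $3J$ chains of length $1$, whose outputs form a basis of $K$.
\end{itemize}
Let $K^i$ be generated by the outputs of the chains of length at least $i$. Thus
\begin{equation}\label{filt}
K^1=K,\qquad K^2=\iota(V),\qquad K^3=\iota\{s'=0\},\qquad K^4=\iota\{s'=v_0=0\}.
\end{equation}

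The tags outside the blocks, each with its $1\times1$ entry in $P$, are a tag $*$ and the triples $(\theta,e,i)$ with $e\in\{-1,0,1\}$ and $1\leq i\leq l(\theta)$. Let $h$ be the vector which equals $(2,2,2,1,1,1,1,1)$ on every block and vanishes elsewhere. Choose a positive integer $\kappa$ which is larger than the absolute values of all entries of all outputs. The non-zero entries of $T$ are the following, where $\rho$ and $\lambda$ run through the tags in the blocks:
\begin{gather*}
T(*,*)=1,\qquad T(\lambda,*)=h_\lambda,\qquad T(*,\rho)=h_\rho,\qquad T(*,(\theta,e,1))=1,\\
T((\theta,e,i),(\theta,e,i+1))=1,\qquad T((\theta,e,l(\theta)),\rho)=\kappa h_\rho+e\,o_\theta(\rho).
\end{gather*}
Set $Y:=Y(P,T)$. The letter with both tags equal to $*$ is denoted by $1$.

The presentation from Section \ref{idle} is strongly connected and has loops, so $Y$ is mixing. The rows of $P$ are distinct and every tag is the left tag of a letter, so the presentation is follower-separated. It is therefore the minimal right-resolving presentation of $Y$, by Corollary 3.3.19 in \cite{LM}.

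\subsection{A splitting}

Let $H$ consist of the vectors supported on the blocks which satisfy $x_i=2x_{i+4}$, $i=0,1,2$, in every block. Then $h\in H$, and $H$ is a complement of both $K$ and $C$ in the lattice of vectors supported on the blocks. Define $F,B\subseteq\Z^R$ and $F',B'\subseteq\Z^\Lambda$ by the generators
\begin{align*}
F&:\ H,\ e_*,\ e_{\theta,0,i},\ e_{\theta,1,i}+e_{\theta,-1,i},
&B&:\ b_{\theta,i}:=e_{\theta,1,i}-e_{\theta,0,i},\\
F'&:\ H,\ e_*,\ e_{\theta,-1,i},\ e_{\theta,0,i}+e_{\theta,1,i},
&B'&:\ e_{\theta,1,i}-e_{\theta,-1,i}.
\end{align*}
Then $\Z^R=F\oplus B\oplus K$ and $\Z^\Lambda=F'\oplus B'\oplus C$. The form $xPy$ pairs $F$ perfectly with $F'$ and $B$ perfectly with $B'$. On $H$ this holds because the rank of $P_\circ$ is the same over all fields. The form vanishes on $F\times B'$ and on $B\times F'$.

Put $\nu:=PT$. Inspection of $T$ shows that
\begin{equation}\label{nu}
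F\nu\subseteq F,\qquad K\nu=0,\qquad b_{\theta,i}\,\nu=b_{\theta,i+1}\ \ (i<l(\theta)),\qquad b_{\theta,l(\theta)}\,\nu=o_\theta .
\end{equation}
Every column of $T$ lies in $F'\oplus B'$. Since $(x\nu)Py=xP(TPy)$, it follows from \eqref{nu} that $F'$ and $B'$ are invariant under $TP$. Let $A_F$ be the restriction of $I+\nu$ to $F$. It depends on $m$, $J$ and $\kappa$, but not on the outputs.

\begin{lemma}\label{split}
Consider a rectangle system for $P$, an integer $k\geq1$, and an endomorphism $A$ of $M$ such that
$$
\br(x)A=\br(x(I+PT)^k),\qquad A\,\bc(y)=\bc((I+TP)^ky).
$$
Let $M'\subseteq M$ be the annihilator of $\bc(F'\oplus B')$. Then $\br$ is injective on $F\oplus B$, we have $\br(K)\subseteq M'$, and
$$
M=\br(F)\oplus E,\qquad\text{where }E:=\br(B)\oplus M'.
$$
The lattices $\br(F)$, $E$ and $M'$ are $A$-invariant, and $A$ acts on $\br(F)$ as $A_F^k$.
\end{lemma}

\begin{proof}
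This follows from the perfect pairings and the invariance of $F$, $F'$ and $B'$, because $E$ is the annihilator of $\bc(F')$.
\end{proof}

Finally we define the modules we are after. For $n\geq1$ let $E_n:=B\oplus\Z^{3J}$, and let $\omega_1,\dots,\omega_{3J}$ be the basis of the second summand. Let $\nu_n$ be the endomorphism of $E_n$ which vanishes on $\Z^{3J}$ and sends $b_{\theta,i}$ to $b_{\theta,i+1}$ for $i<l(\theta)$. It sends the last vectors of the chains to
\begin{itemize}
\item $n\omega_1,\omega_2,\dots,\omega_{2m+2}$ for the chains of length $4$,
\item $\omega_1$ for the chain of length $3$, and $0$ for the chain of length $2$,
\item $\omega_1,\dots,\omega_{2J},0,\dots,0$ for the chains of length $1$.
\end{itemize}
Set $A_n:=A_F\oplus(I+\nu_n)$. Note that
\begin{equation}\label{zeta}
\det(I-tA_n)=\det(I-tA_F)(1-t)^{\rk B+3J}=\det(I-t(I+PT)).
\end{equation}

\section{From solutions to covers}

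\subsection{Realizing a rectangle system}

Take a full rectangle system for each block, and a system with one state for each of the other tags. Their disjoint union is a full rectangle system for $P$. Let $A_M$ be the endomorphism
$$
zA_M:=z+\sum_{\lambda,\rho}T(\lambda,\rho)\,\big(z\,\bc(e_\lambda)\big)\,\br(e_\rho)
$$
of its lattice $M$. It satisfies the assumptions of Lemma \ref{split} with $k=1$.

The system gives a presentation of $Y$ with a loop labeled $0$ at every state. That presentation has too many fixed points, since $\Delta$ and $\Delta'$ contribute to the eigenvalue $1$. The next proposition removes their contribution.

\begin{prop}\label{realize}
One can construct a presentation of $Y$ whose adjacency matrix $A$ is primitive and satisfies $\D(A)\simeq\D(A_M)$.
\end{prop}

\begin{proof}
\emph{Step 1: Replacing fixed points by cycles.} Let $\mu=\rk\Delta$ and $\mu'=\rk\Delta'$. The blocks have at least $\mu+\mu'$ states, so we can choose disjoint sets $D$ and $D'$ of such states with $\#D=\mu$ and $\#D'=\mu'$. Let $p=2\tau$ be a large even number. Replace each $q\in D\cup D'$ by $p$ copies $q_0,\dots,q_{p-1}$.

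In a row set, replace a state from $D$ by any one of its copies, allowing all choices, and replace a state from $D'$ by all its copies. In a column set, do the same with $D$ and $D'$ interchanged. This gives a rectangle system on a set $\tilde Q$, with groups $\tilde\Delta$ and $\tilde\Delta'$.

Consider the row vectors which are constant on the copies of each $q\in D'$. Map them onto $\Z^Q$ by taking the common value at the states in $D'$ and the sum over the copies at the states in $D$. Then $\tilde\Delta$ is the preimage of $\Delta$, and $\tilde\Delta'^\perp$ is the preimage of $\Delta'^\perp$. A symmetric description holds for columns. So the new system is full and has the same $M$, $\br$ and $\bc$.

Let $\Omega$ be the permutation matrix of $q_i\mapsto q_{i+1}$, with indices modulo $p$, fixing the other states. It permutes the row sets and the column sets of each tag, and it induces the identity on $M$.

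\emph{Step 2: The graph.} Fix a row set $r_\rho$ and a column set $c_\lambda$ for every tag. Start with the labeled graph on $\tilde Q$ in which the letter $0$ has the matrix $\Omega$ and a letter $a\neq0$ has the matrix $c_{\lambda(a)}r_{\rho(a)}$. Let $A_0$ be its adjacency matrix.

An \emph{excursion} is a word $aub$, where $a$ is a letter from a block tag to $*$, $u$ is a possibly empty word in the letters $0$ and $1$, and $b$ is a letter from $*$ to a block tag. We shall choose a finite set $\mathcal W$ of excursions of length less than $p$. To each $w\in\mathcal W$ we assign a matrix $M_w$ of zeros and ones, of one of the two forms
\begin{equation}\label{forms}
cr+e_q(r'-r)\quad(q\in c),\qquad\qquad cr+(c'-c)e_q^{\mathsf T}\quad(q\in r).
\end{equation}
Here $c,c'$ are column sets with tag $\lambda(w)$, and $r,r'$ are row sets with tag $\rho(w)$.

Modify the graph as follows. For each letter $a$ from a block tag to $*$, add vertices $[au]$ for the words $u$ in $0,1$ with $|u|<p$. Let the edges labeled $a$ end at $[a]$ instead of at $*$. From $[au]$ draw edges labeled $0$ and $1$ to $[au0]$ and $[au1]$, or to $*$ when $|u|=p-1$. For each letter $b\neq1$ with left tag $*$, draw edges labeled $b$ from $[au]$ to the states in $r_{\rho(b)}$, unless $aub\in\mathcal W$. Finally, for each $w\in\mathcal W$ and each non-zero entry $M_w(q,q')$, add a new path from $q$ to $q'$ labeled $w$. Let $A$ be the adjacency matrix of the result.

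This graph presents $Y$. Indeed, suppose that a path reads $a0^jb$, and that the vertex preceding $b$ is in $\tilde Q$. This vertex lies in a row set with tag $\rho(a)$ and in a column set with tag $\lambda(b)$, so \eqref{rule} holds. At the new vertices \eqref{rule} holds by construction.

Conversely, let $r_0$ be a row set with tag $\rho$. Then $r_0\Omega$ is a row set with tag $\rho$. If $P(\rho,\lambda(a))=1$ we have $r_0c_{\lambda(a)}r_{\rho(a)}=r_{\rho(a)}$. If $P(\rho,\lambda(w))=1$, then $r_0M_w$ is a row set with tag $\rho(w)$. By induction, every word of $Y$ which begins with $1$ can be read from $*$. Every word of $Y$ occurs in such a word.

For each state $q$ belonging to a block we put two words in $\mathcal W$. One has the matrix $cr_\rho$ with $q\in c$, and the other has the matrix $c_\lambda r$ with $q\in r$. Every $r_\rho$ meets some $c_\lambda$, and vice versa. So $q$ is connected to $*$ in both directions, and the graph is strongly connected. There is a loop at $*$, so $A$ is primitive.

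\emph{Step 3: The module.} Every cycle meets $\tilde Q$. Put
$$
\Phi(t):=\sum_{w\in\mathcal W}t^{|w|}\big(M_w-c_{\lambda(w)}r_{\rho(w)}\big).
$$
The row of $I-tA_0$ indexed by $*$ is $(1-2t)e_*-t\psi$, where $\psi$ is the sum of the $r_{\rho(b)}$ over the letters $b\neq1$ with left tag $*$. Disregarding $\mathcal W$, the vertices $[au]$ replace an arrival $e_*$ at $*$ by
$$
(2t)^pe_*+\sum_{j<p}(2t)^jt\psi=e_*-\sum_{j<p}(2t)^j\big((1-2t)e_*-t\psi\big).
$$
Hence $I-A(t)$ is obtained from $I-tA_0-\Phi(t)$ by adding multiples of the row $*$ to other rows. It follows that
$$
\D(A)\simeq\coker\big(I-tA_0-\Phi(t)\big).
$$

The operator $I-tA_0-\Phi(t)$ preserves the flag $\tilde\Delta\subseteq\tilde\Delta'^\perp\subseteq\Z^{\tilde Q}$, with scalars extended to $\Z[t,t^{-1}]$. On the middle quotient $M$ it equals $I-tA_M$. Indeed, $\Phi(t)$ vanishes there, since both matrices in \eqref{forms} act on $M$ as $z\mapsto(z\,\bc(e_{\lambda(w)}))\,\br(e_{\rho(w)})$.

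The top quotient is dual to $\tilde\Delta'$. So it remains to choose $\mathcal W$ such that the operator is invertible on $\tilde\Delta$ and on $\tilde\Delta'$. On these two lattices $A_0$ acts as $\Omega$, and every product $cr$ acts as zero. A matrix of the first form in \eqref{forms} therefore acts on $\tilde\Delta$ by
\begin{equation}\label{elem}
z\mapsto z(q)(r'-r),
\end{equation}
and it acts on $\tilde\Delta'$ as zero. For the second form the roles are reversed. The two lattices can thus be treated separately, using different words. By symmetry we only treat $\tilde\Delta$.

\emph{Step 4: The choice of words.} Write $D=\{q^1,\dots,q^\mu\}$, and let $\delta_1,\dots,\delta_\mu$ be a basis of $\Delta$. Lift $\delta_i$ to $\tilde\delta_i\in\tilde\Delta$ by using the copy $q_0$ for $q\in D$ and all copies for $q\in D'$. Set $d_{i,j}:=e_{q^i_j}-e_{q^i_{j+1}}$ for $0\leq j\leq p-2$, and $d_i:=d_{i,p-2}$. The vectors $\tilde\delta_i$ and $d_{i,j}$ form a basis of $\tilde\Delta$, and
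$$
d_{i,j}\Omega=d_{i,j+1}\ \ (j<p-2),\qquad d_i\Omega=-\sum_jd_{i,j},\qquad
\tilde\delta_i\Omega=\tilde\delta_i-\sum_l\delta_i(q^l)d_{l,0}.
$$
We want $\Phi(t)$ to vanish on $d_{i,j}$ for $j<p-2$, and to satisfy
\begin{equation}\label{want}
d_i\Phi(t)=-t^\tau\tilde\delta_i,\qquad\tilde\delta_i\Phi(t)=t^\tau d_i+t^{p-1}\sum_l\delta_i(q^l)d_l .
\end{equation}
In the cokernel of $I-t\Omega-\Phi(t)$ on $\tilde\Delta$ we then have $d_{i,j}=t^{p-2-j}d_i$, and the remaining relations are
$$
(1+t+\dots+t^{p-1})d_i+t^\tau\tilde\delta_i=0,\qquad-t^\tau d_i+(1-t)\tilde\delta_i=0 .
$$
Their determinant is $1-t^p+t^{2\tau}=1$. So the operator is surjective, and hence invertible.

To obtain \eqref{want} we write its coefficients as sums of maps \eqref{elem}, and count. The coefficient of $d_i$ in a vector $z\in\tilde\Delta$ is $-z(q^i_{p-1})$. Since $\Delta$ is pure, the coefficient of $\tilde\delta_i$ is an integer combination of coordinates of $z$, in which the absolute values of the coefficients sum to $O(p)$. The vector $d_i$ is a difference of two row sets with the same tag. Since the system is full, $\tilde\delta_i$ is a sum of such differences, their number being independent of $p$.

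Each coefficient in \eqref{want} is therefore a sum of $O(p)$ maps \eqref{elem}. Any such map is realized by an excursion with suitable tags, because $q$ lies in a column set. The connecting words of Step 2 also number $O(p)$, and they do not affect \eqref{want}. For each pair of block tags there are at least $2^{\tau-2}$ excursions of length $\tau$, and at least as many of length $p-1$. When $p$ is large we can thus use distinct words for all purposes. All the steps are effective.
\end{proof}

\subsection{The cover determined by a solution}

\begin{prop}\label{suff}
From a solution $x$ of \eqref{eqs} with $|x_0|=n\geq1$ one can construct a presentation of $Y$ whose adjacency matrix $A$ is primitive and satisfies $\D(A)\simeq\D(A_n)$.
\end{prop}

\begin{proof}
In the $j$th block use the system from Lemma \ref{slopes} for the integer $\sigma_j$ in \eqref{sigma}. By Proposition \ref{realize} and Lemma \ref{split} it suffices to show that $(E,A_M)$ is isomorphic to $(E_n,I+\nu_n)$.

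The lattice $M'$ has rank $3J$, and $A_M$ is the identity on it because the columns of $T$ lie in $F'\oplus B'$. The subgroup $\br(K)=M'\cap\br(\Z^R)$ is pure of rank $2J$. By \eqref{nu}, $A_M-I$ moves the vectors $\br(b_{\theta,i})$ along their chains, and sends the last one to $\br(o_\theta)$. It remains to bring these outputs to normal form.

Put $\xi_i:=\br\iota(e_{v_i})$ and $\xi'_i:=\br\iota(e_{v'_i})$. The functional $a_1\alpha+a_2\beta+a_3\gamma\mapsto a_2-\sigma_ja_1$ on the $j$th block vanishes on $N$, and its composition with $\iota$ is $g_j-\sigma_jf_j$. These compositions include all the forms $v_i-x_is$ and $v'_i-x_is'$. It follows that $\xi_0,\dots,\xi_m,\xi'_0,\dots,\xi'_m$ can be extended to a basis $\omega_1,\dots,\omega_{3J}$ of $M'$ whose first $2J$ vectors are a basis of $\br(K)$. Since $\iota(\Pi_x)\subseteq N$ by \eqref{sigma},
$$
\br\iota(e_s)=-\sum_ix_i\xi_i,\qquad\br\iota(e_{s'})=-\sum_ix_i\xi'_i .
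$$

We may change the basis by adding to a chain of length $l$ an integer multiple of the last $l$ vectors of another chain of length at least $l$. This adds the same multiple of the second output to the first. In this way the output $\br\iota(e_s)$ is changed to $-x_0\xi_0$, and the output $\br\iota(e_{s'})$ to $0$. After a change of sign, if necessary, the former is $n\omega_1$.

The outputs of the chains of length $1$ generate $\br(K)$. A change of basis among these chains turns them into $\omega_1,\dots,\omega_{2J},0,\dots,0$.
\end{proof}

\section{From covers to solutions}

Throughout this section we fix $k,n\geq1$ and assume that $Y^k$ is presented by a strongly connected labeled graph whose adjacency matrix $A$ satisfies $\D(A)\simeq\D(A_n^k)$. Let $Q$ be its vertex set, and set
$$
\chi(t):=\det(I-tA_F^k)(1-t)^{\rk B}.
$$
This is the determinant of $I-t(I+PT)^k$ on $\Z^R/K$, and
\begin{equation}\label{det}
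\det(I-tA)=\chi(t)(1-t)^{3J}.
\end{equation}
By \eqref{zeta}, $X_A$ has the entropy of $Y^k$. Hence two paths with the same label and the same endpoints coincide, by Theorem 8.1.16 in \cite{LM}. Letters and words are from now on those of $Y^k=Y(P,T_k)$.

\subsection{The rectangle system of a cover}

The following set-up is the usual one for the degree of a code, cf.\ \S9.1 in \cite{LM}. Choose a word $u=u^-au^+$, with a marked letter $a$, such that the number $d$ of edges which occur at the marked position in paths labeled $u$ is as small as possible. Call these edges $\varepsilon_1,\dots,\varepsilon_d$. By extending $u$ we may assume that it contains a non-zero letter.

When $uw$ is a word, let $r^w_i\in\Z^Q$ count, by terminal vertex, the paths labeled $au^+w$ which begin with $\varepsilon_i$. When $w'u$ is a word, let $c^{w'}_j$ count, by initial vertex, the paths labeled $w'u^-a$ which end with $\varepsilon_j$. These are vectors of zeros and ones. We have
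\begin{equation}\label{step}
r^w_iA=\sum_br^{wb}_i,
\end{equation}
where $b$ runs through the letters for which $uwb$ is a word. A similar formula holds for $Ac^{w'}_j$.

Consider the $d\times d$ matrix $\Theta=(r^w_ic^{w'}_j)$. If $P(\rho(uw),\lambda(w'u))=0$, then $uww'u$ is not a word and $\Theta=0$. Otherwise $\Theta$ has no zero row or column, by minimality of $d$. Its powers count paths with given label and given first and last edges, so their entries are at most $1$. If a row of $\Theta$ contained two ones, the sum of the entries of $\Theta^j$ would be strictly increasing in $j$, which is impossible. So $\Theta$ is a permutation matrix.

\begin{lemma}\label{degree}
$d=1$.
\end{lemma}

\begin{proof}
Assume that a prime $\pi$ divides $d$, and work over the field with $\pi$ elements. Let $W$ be the span of the vectors $r^w_i$, and $W_0$ the span of the sums $\sum_ir^w_i$. Both are $A$-invariant.

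The map $z\mapsto\big(z\sum_jc^{w'}_j\big)_{w'}$ sends $r^w_i$ to $\big(P(\rho(uw),\lambda(w'u))\big)_{w'}$. All tags occur here. So the rule $r^w_i\mapsto e_{\rho(uw)}$ defines a linear surjection from $W$ onto the reduction of $\Z^R/K$. By \eqref{step} it intertwines $A$ with $(I+PT)^k$. It vanishes on $W_0$, since $\pi$ divides $d$.

The map $z\mapsto(zc^{w'}_1)_{w'}$ shows in the same way that $\sum_ir^w_i\mapsto e_{\rho(uw)}$ defines an intertwining surjection from $W_0$ onto the same space. Consequently $\chi^2$ divides $\det(I-tA)$ modulo $\pi$. By \eqref{det}, $\chi$ divides $(1-t)^{3J}$ modulo $\pi$. This is impossible, because $\rk B>3J$.
\end{proof}

The vectors $r^w_1$, with tag $\rho(uw)$, and $c^{w'}_1$, with tag $\lambda(w'u)$, therefore form a rectangle system for $P$. By \eqref{step} and its analogue for columns, $\Delta$ and $\Delta'$ are $A$-invariant. For the same reason the endomorphism of $M$ induced by $A$ satisfies the assumptions of Lemma \ref{split}. We use the notation of that lemma.

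\begin{lemma}\label{tight}
We have $N=\bigoplus_j(N\cap K_j)$, and $A$ is nilpotent on $\Delta$ and on $\Z^Q/\Delta'^\perp$. Let $M'_0\subseteq M'$ consist of the vectors annihilated by a power of $A$. Then $M'/M'_0$ is a lattice of rank $3J$ in which $\br(K)$ embeds, and $A-I$ maps it into the rational span of $\br(K)$.
\end{lemma}

\begin{proof}
By Lemma \ref{split} and \eqref{det}, the determinants of $I-tA$ on $\Delta$, on $\Z^Q/\Delta'^\perp$ and on $M'$ have the product $(1-t)^{3J}$.

The subgroup $\br(K)\subseteq M'$ has rank $3J-\rk N$ and is fixed pointwise by $A$. The functionals in $\bc(C)$ are fixed by $A$, and they vanish on $\br(\Z^R)$. So their restrictions to $M'$ form a group of rank $3J-\rk N'$ which annihilates $\br(K)$. The determinant on $M'$ is thus divisible by $(1-t)^{6J-\rk N-\rk N'}$.

By Lemma \ref{orth} the exponent is at least $3J$. It must therefore equal $3J$, and $N$ splits as stated. The determinant on $M'$ is $(1-t)^{3J}$, and the two other determinants are $1$. This gives the nilpotency and the rank of $M'/M'_0$.

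The pure subgroup $M'_0$ meets $\br(K)$ trivially and is annihilated by $\bc(C)$. The annihilator of $\bc(C)$ in $M'/M'_0$ has rank $\rk N'=\rk\br(K)$. It contains $\br(K)$, and it contains the image of $A-I$.
\end{proof}

\subsection{Reading off a solution}

\begin{prop}\label{nec}
Under the assumptions of this section, the system \eqref{eqs} has a solution with $|x_0|=n$.
\end{prop}

\begin{proof}
The cokernel of $(I-A)^i$ does not change when we discard an invariant sublattice or a quotient on which $A$ is nilpotent. By Lemma \ref{tight} we may thus replace $\Z^Q$ by $M$, and then $M'$ by $M'/M'_0$. After this, $\rk E=\rk E_n$ and $M'(A-I)^2=0$.

Both $A$ and $A_n^k$ have the direct summand $A_F^k$. Hence, for every $i$, the cokernel of $(A-I)^i$ on $E$ and the cokernel of $((I+\nu_n)^k-I)^i$ on $E_n$ have the same rank and torsion subgroups of the same order. We compute these numbers.

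By \eqref{nu}, $\nu$ induces a nilpotent endomorphism of $\br(B\oplus K)$. On this lattice $A-I=\nu G$, where $G=\sum_{j\geq1}\binom kj\nu^{j-1}$. Let $B_{>i}$ be generated by the $b_{\theta,j}$ with $j>i$. Then
$$
\Gamma_i:=\br(B)\nu^i=\br(B_{>i})\oplus\br(K^i)
$$
is $\nu$-invariant, and $G$ has determinant $k^{\rk\Gamma_i}$ on it.

For $i\geq2$ we have $E(A-I)^i=\Gamma_iG^i$. For $i=1$, the group $E(A-I)$ has the same rational span as $\Gamma_1$, by Lemma \ref{tight}. So the cokernel on $E$ has rank $\rk E-\rk\Gamma_i$ for all $i\geq1$. For $i\geq2$ its torsion subgroup has order
$$
k^{\,i\rk\Gamma_i}\cdot\#\operatorname{Tors}\big(M'/\br(K^i)\big).
$$
The same formulas hold for $E_n$, with $\Z^{3J}$ in place of $M'$ and the outputs of $\nu_n$ in place of the $\br(o_\theta)$. Comparing for $i=1,2,3,4$ we find the following.
\begin{itemize}
\item $\br(K)$ has rank $2J$, so $\rk N=J$.
\item $\br(K^2)$, $\br(K^3)$ and $\br(K^4)$ all have rank $2m+2$.
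\item $\br(K^2)$ and $\br(K^3)$ are pure in $M'$, and $\#\operatorname{Tors}(M'/\br(K^4))=n$.
\end{itemize}
Hence $\br(K^3)=\br(K^2)$, and $\br(K^4)$ has index $n$ in this group.

Set $\Pi:=\iota^{-1}(N)$. It is a pure subgroup of $V$, and $V/\Pi\simeq\br(K^2)$, so it has rank $2$. By \eqref{filt} the two statements just obtained say that $s'(\Pi)=\Z$ and that $(s',v_0)(\Pi)$ has index $n$ in $\Z^2$.

Since $N=\bigoplus_j(N\cap K_j)$, the group $N\cap K_j$ contains $f_j(z)\alpha+g_j(z)\beta$ for all $z\in\Pi$. Therefore
$$
\sum_j\rk\,(f_j,g_j)|_\Pi\leq\rk N=J,
$$
and Lemma \ref{plane} gives the solution.
\end{proof}

\section{The proof of the theorem and its consequences}\label{final}

\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{dprm} there is a system \eqref{eqs} such that a positive integer $n$ belongs to $S$ exactly when there is a solution with $|x_0|=n$. Consider also the trivial system obtained by replacing each equation with $0\cdot0=0$. The two systems have the same $m$ and $J$, and we choose a $\kappa$ which works for both. They then have the same matrices $A_n$.

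Let $Y$ be the sofic shift of the first system. The trivial system has the solution $(n,0,\dots,0)$. Proposition \ref{suff}, applied to this solution, constructs a primitive matrix whose module is $\D(A_n)$. Let $X_n$ be its edge shift. The sequence is computable, and by \eqref{zeta} the zeta function of $X_n$ is that of the minimal right-resolving cover of $Y$.

Assume a). By Proposition \ref{suff}, $Y$ is a factor of $X_A$ for a primitive matrix $A$ with $\D(A)\simeq\D(A_n)$. By Theorem \ref{ashley}, $X_n$ factors onto $X_A$. This gives b), and b) implies c).

Assume c). After passing to a higher block presentation of $X_n^k$, the factor map is given by a labeling of a strongly connected graph. The adjacency matrix $A$ of this graph satisfies $\D(A)\simeq\D(A_n^k)$. So a) follows from Proposition \ref{nec}. \qed

\subsection{Consequences}

For a sofic shift $Y$, the set of primitive matrices $A$ such that $X_A$ factors onto $Y$ is recursively enumerable. Indeed, one can list the sliding block codes on $X_A$ and test whether the image is $Y$, cf.\ \S3.4 in \cite{LM}. By Theorem \ref{main} nothing better holds in general.

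\begin{corollary}
There is a mixing sofic shift $Y$ with the following properties.
\begin{itemize}
\item[a)] The set of primitive matrices $A$ such that $X_A$ factors onto $Y$ is a complete recursively enumerable set. In particular, it is not decidable.
\item[b)] It is undecidable whether $X_A^k$ factors onto $Y^k$ for some $k$, and also whether it does so for all large $k$.
\item[c)] It is undecidable whether $Y$ has a mixing cover which is shift equivalent to a given matrix.
\item[d)] There is no computable function of $A$ which bounds the smallest window size of a factor map $X_A\to Y$ whenever such a map exists.
\end{itemize}
All four statements remain true when $A$ is required to have the zeta function of the minimal right-resolving cover of $Y$.
\end{corollary}

\begin{proof}
Take for $S$ a complete recursively enumerable set. Then a) and b) follow from Theorem \ref{main}, and c) follows from Propositions \ref{suff} and \ref{nec}. A bound as in d) would give an algorithm for a).
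\end{proof}

We end with an instance of the construction for a single equation.

\begin{example}
Take the equation $x_1\cdot x_1=x_0$. Here $m=1$, and the seven pairs of forms are
\begin{gather*}
(s',v'_0),\quad(s',v'_1),\quad(s,v_0),\quad(s+s',v_0+v'_0),\\
(s,v_1),\quad(s+s',v_1+v'_1),\quad(s+v'_1,v_1+v'_0),
\end{gather*}
so $Y$ is built from $J=127$ cyclic blocks. The mixing SFTs $X_1,X_2,X_3,\dots$ all have the zeta function of the minimal right-resolving cover of $Y$, and $X_n$ is a cover of $Y$ exactly when $n$ is a perfect square.
\end{example}

\end{document}
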